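# Line-tension limits for three-dimensional particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the line-tension energy of dislocations from a system of identical interacting particles in three dimensions. The energy is invariant under rigid motions and permutations, and is defined on arbitrary point sets with a hard core. There is no reference lattice, slip variable, core regularization or diluteness assumption. We prove compactness and Γ-convergence to the sum of linear elasticity and the relaxed line tension. The hypotheses hold for a class of radial pair potentials with face-centered cubic ground state.

**Contents.** 1 Introduction. 2 Line dislocations in linear elasticity. 3 Model and main results. 4 From particles to a strain field. 5 Straight dislocations in a cylinder. 6 Compactness and lower bound. 7 Upper bound. 8 Proofs of the main results.

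## 1 Introduction

Crystals deform plastically through dislocations, line defects whose energy is to leading order proportional to their length. In the models used to justify this approximation, the dislocations are among the variables: one starts from a measure concentrated on curves, or from a slip field on a reference lattice. A crystal, however, is only a set of atoms. We derive the lines, their Burgers vectors and their energy from the positions of the atoms.

We consider energies of the form
$$\sum_{y\in X\cap\Omega}V\big(\varepsilon^{-1}(X-y)\big),$$
where $X\subset\mathbb R^3$ is the set of atoms and $\varepsilon$ is the atomic distance. The site energy $V$ is frame indifferent, has finite range, and is minimized by the rotations of a Bravais lattice $\mathcal B$. The set $X$ may contain vacancies, interstitials, voids, stacking faults, disclinations and rotated grains. After division by $\varepsilon^{-1}\log\frac1\varepsilon$, the energies Γ-converge to
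$$\int_\Omega\tfrac12\mathbb C_Q\nabla u\cdot\nabla u\,dx+\int_\gamma\psi^{\rm rel}(b,Qt)\,d\mathcal H^1. \tag{1.1}$$
Here $Q$ is the orientation of the crystal, $u$ is an elastic displacement, and $\mathbb C$ is the Cauchy–Born tensor of $V$. The dislocation measure $b\otimes t\,\mathcal H^1\llcorner\gamma$ is identified by counting lattice steps along Burgers circuits. Conti, Garroni and Marziani [6] obtained (1.1) from continuum models with dilute dislocations. Our result shows that it is the limit of the particle system itself, and that no other defect contributes at this scale.

Section 2 collects facts on dislocations in linear elasticity, and Section 3 states the results. In Section 4 we show that a configuration of bounded rescaled energy is a single crystal outside a set of perimeter $\varepsilon\log^4\frac1\varepsilon$. The local orientation is known only up to the point group, so rigidity estimates for strain fields do not apply. We use instead Nye's relation between lattice curvature and strain [21], in a form invariant under the point group.

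Section 5 gives the sharp bound around a straight line, allowing other small defects nearby. Section 6 treats the defect set, whose length may diverge and whose geometry is arbitrary. By the traveling salesman theorem of Jones and Okikiolu [18, 22], at most scales this set consists of isolated straight pieces and a much shorter remainder. The straight pieces are paid for by the energy, and finitely many iterations eliminate the remainder. Section 7 contains the construction, and Section 8 completes the proofs.

The three-dimensional line-tension limit was first derived in [9], and extended to nonlinear elasticity in [14, 6]. The closest result to ours is by Conti, Garroni and Ortiz [10], for a harmonic variant of the Ariza–Ortiz model [2] with a reference lattice and a slip variable. These papers all assume diluteness, a condition that has no natural counterpart for point sets. Separation assumptions were removed in two dimensions in [11, 15]. For slip in one plane they are avoided in [8], from which we take the idea of selecting a good scale. The scalar Ginzburg–Landau problem is treated in [1].

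A description of dislocated crystals without a reference configuration was proposed by Luckhaus and Mugnai [20]. Γ-limits for unlabelled particles are known at the surface scaling, for rigid interactions [13, 19]. Linear elasticity was derived from labelled, defect-free lattices in [3, 24].

We assume that $\Omega$ is convex and that the lattice is a nondegenerate ground state. We verify the latter for narrow-well pair potentials, using Hales's theorem on twelve-neighbour packings [16]; see [12] for crystallization with three-body terms. Long-range potentials such as Lennard-Jones, and higher energy regimes, are not covered.

## 2 Line dislocations in linear elasticity

Throughout, $L:=\log\frac1\varepsilon$, curl acts on rows, and $(A)_r$ is the open $r$-neighbourhood of $A$. Constants $c,C$ do not depend on $\varepsilon$. A *cover* $N$ is a finite union of closed balls, considered together with these balls, and $\|N\|$ is the sum of their squared radii.

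Let $\mathbb C$ be a symmetric tensor that vanishes on skew matrices and is positive definite on symmetric ones. For $Q\in\mathrm{SO}(3)$ set
$$W_Q(A):=\tfrac12\mathbb C_QA\cdot A:=\tfrac12\mathbb C(QAQ^T)\cdot(QAQ^T).$$
Then $W_Q\le(1+C|Q-Q'|)W_{Q'}$.

### 2.1 Line tension and relaxation

Let $\vartheta$ be the polar angle about the $x_3$-axis. The field $A_b:=b\otimes\nabla\vartheta/2\pi$ has curl $b\otimes e_3\mathcal H^1\llcorner\mathbb Re_3$. Let $T_h^{R,r}$ be the hollow cylinder with this axis, height $h$ and radii $r<R\le h$. By [6, Lemmas 2.5 and 3.1], the line tension is given by
$$\psi(b,Qe_3)=\lim_{r\to0}\frac1{h\log(R/r)}\inf_{v\in W^{1,1}}\int_{T_h^{R,r}}W_Q(Q^TA_b+\nabla v)\,dx, \tag{2.1}$$
and $c|b|^2\le\psi(b,t)\le C|b|^2$. The quotients in (2.1) are uniformly bounded quadratic forms in $b$, equi-Lipschitz in $Q$. The convergence is therefore uniform in $|b|=1$ and $Q$.

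We write $\mathcal M^1_{\mathcal B}(D)$ for the finite divergence-free measures $\mu=b\otimes t\,\mathcal H^1\llcorner\gamma$ on $D$, with $\gamma$ rectifiable, $t$ its tangent and $b\in\mathcal B$. A *network* is a finite sum of segments with constant multiplicities in $\mathcal B$. It is *closed* in $D$ if it is divergence free there.

The relaxed line tension $\psi^{\rm rel}(b,t)$ is the infimum of $\int\psi\,d\mathcal H^1$ over the measures in $\mathcal M^1_{\mathcal B}(B_{1/2})$ that equal $b\otimes t\,\mathcal H^1\llcorner\mathbb Rt$ near $\partial B_{1/2}$. We set $\Psi_Q(\mu,D):=\int_{\gamma\cap D}\psi(b,Qt)\,d\mathcal H^1$, define $\Psi_Q^{\rm rel}$ likewise, and omit $D=\mathbb R^3$.

**Theorem 2.1** (from [6, 7, 9]). *Let $D$ be a bounded Lipschitz set.*

*(i) We have $c|b|\le\psi^{\rm rel}\le\min\{\psi,C|b|\}$ on $\mathcal B\times S^2$. Sequences of bounded mass in $\mathcal M^1_{\mathcal B}(D)$ have subsequences converging weakly-∗ in this class, and $\Psi_Q^{\rm rel}(\cdot,D)$ is lower semicontinuous.*

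*(ii) Each $\mu\in\mathcal M^1_{\mathcal B}(D)$ is the curl of a field $A$ with $\|A\|_{L^{3/2}(D)}\le C|\mu|(D)$.*

*(iii) Each $\mu\in\mathcal M^1_{\mathcal B}(D)$ is the weak-∗ limit in $D$ of networks $\mu_j$, closed in $\mathbb R^3$, with $|\mu_j|(\partial D)=0$ and $\limsup\Psi_Q(\mu_j,D)\le\Psi^{\rm rel}_Q(\mu,D)$.*

*(iv) Let $\mu$ be a network closed in $\mathbb R^3$, with support $\gamma$, and let $d:=\operatorname{dist}(\cdot,\gamma)$. There is $\xi$ with $\operatorname{curl}\xi=Q^T\mu$, $|\xi|\le C/d$, $|\nabla\xi|\le C/d^2$, and*
$$L^{-1}W_Q(\xi)1_{\{d>\varepsilon\}}\,dx\overset{*}{\rightharpoonup}\psi(b,Qt)\,\mathcal H^1\llcorner\gamma .$$

For (i) see [7, Lemmas 2.3, 3.2 and Theorems 2.4, 3.1]. Part (ii) combines [7, Lemma 2.3] with [6, Theorem 2.2]. Part (iii) is Step 2 of the proof of [6, Theorem 6.5]. Part (iv) is [6, Theorem 2.2, Proposition 6.1]; the gradient bound holds because $\xi$ is given by a smooth $(-2)$-homogeneous kernel.

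### 2.2 Burgers circuits

Let $D$ be convex. For almost every oriented triangle $\triangle$ with vertices $x,y,z\in D$ and normal $n$, the flux
$$b_\mu(x,y,z):=\sum_{p\in\gamma\cap\triangle}b(p)\operatorname{sign}(t(p)\cdot n)\in\mathcal B$$
is well defined.

**Lemma 2.2.** *The function $b_\mu$ determines $\mu$. If $\mu_j\overset{*}{\rightharpoonup}\mu$ in $\mathcal M^1_{\mathcal B}(D)$ with bounded mass, then $b_{\mu_j}\to b_\mu$ in measure on $D^3$.*

*Proof.* Fix $\triangle$. By the area formula, the flux $f(x)$ through $x+\triangle$ is the convolution of $\mu n$ with $\mathcal H^2\llcorner(-\triangle)$. Shrinking $\triangle$ recovers $\mu n$. Since $\operatorname{div}\mu=0$, we have $\partial_v\mu=\operatorname{curl}(\mu\times v)$ for constant $v$. By Stokes' theorem, $\partial_vf$ is a convolution of $\mu$ with a finite measure on $-\partial\triangle$. The functions $f_j$ are thus locally bounded in $BV$, and converge to $f$ in $L^1_{\rm loc}$. Now integrate over the shape of $\triangle$. ∎

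## 3 Model and main results

### 3.1 Main assumptions

Let $P$ be the Voronoi cell of $\mathcal B$ and $G:=\{g\in\mathrm{SO}(3):g\mathcal B=\mathcal B\}$. Fix $r_*>0$ smaller than the minimal distance in $\mathcal B$. A *configuration* is a nonempty set $X\subset\mathbb R^3$ whose points have mutual distances at least $r_*\varepsilon$.

Fix radii $r_0\le r_1$, neither of which is the length of a lattice vector. We assume that $\mathcal B$ has a basis with $\operatorname{diam}\{0,a_1,a_2,a_3\}<r_0$. Every point of $\mathbb R^3$ is then within $\frac{\sqrt3}2r_0$ of $\mathcal B$. For $y\in X$ and $i=0,1$ set
$$Z_i:=\mathcal B\cap B_{r_i},\qquad Y_i(y):=\varepsilon^{-1}(X-y)\cap B_{r_i},\qquad V_y:=V(Y_1(y)).$$
Let $d_y:=\min_Qd_H(Y_0(y),Q^TZ_0)$, where $d_H$ is the Hausdorff distance.

**Assumption $H^V$.**

- **(V1)** $V$ is bounded and nonnegative, $V(Z_1)=0$, and $V(QY)=V(Y)$ for $Q\in\mathrm{SO}(3)$.
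- **(V2)** The map $v\mapsto V(\{z+v(z):z\in Z_1\})$, where $v(0)=0$, is $C^2$ near $v=0$.
- **(V3)** $\sum_{y\in X\cap B_{r_1\varepsilon}(x)}V_y\ge c\,d_x^2$ for all configurations $X$ and all $x\in X$.

Write the map in (V2) as $q(v)+o(|v|^2)$, with $q\ge0$ quadratic, and define
$$\tfrac12\mathbb CA\cdot A:=|P|^{-1}q\big((Az)_{z\in Z_1}\big).$$
Applying (V1) and (V3) to affine images of $\mathcal B$ shows that $\mathbb C$ is as in Section 2, and that $\mathbb C_g=\mathbb C$ for $g\in G$.

Every Bravais lattice admits such a $V$. Take the squared $\ell^2$ distance of $Y$ from the rotations of $Z_1$, minimized over labellings and truncated at 1. Pair interactions are also admissible.

**Proposition 3.1.** *Let $\mathcal B$ be the face-centered cubic lattice with minimal distance 1, and let $r_*=1-\alpha$ with $\alpha>0$ sufficiently small. Let $\varphi:[r_*,\infty)\to\mathbb R$ be bounded and $C^2$ near 1. Assume that for some $c>0$:*

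- *$\varphi(1)=-1$, and $\varphi(r)\ge-1+c(r-1)^2$ for $r\le1+\alpha$;*
- *$\varphi\ge0$ on $(1+\alpha,\infty)$, and $\varphi\ge c$ on $[1.6,1.65]$;*
- *$\varphi=0$ near $\sqrt2$ and on $[1.7,\infty)$.*

*Then $V(Y)=6+\frac12\sum_{y\in Y\setminus\{0\}}\varphi(|y|)$ satisfies $H^V$, and*
$$\mathbb CA\cdot A=\frac{\varphi''(1)}{\sqrt2}\sum_{z\in\mathcal B,\,|z|=1}(z\cdot Az)^2 .$$

The constant 6 subtracts the cohesive energy. The bump, which may be arbitrarily low, gives stacking faults a positive energy.

### 3.2 Γ-convergence to a line tension model

Let $\Omega\subset\mathbb R^3$ be open, bounded and convex, and set
$$F_\varepsilon[X]:=\frac\varepsilon L\sum_{y\in X\cap\Omega}V_y .$$
Let $\bar x$ be the atom nearest to $x$, and $[\zeta]$ the point of $\mathcal B$ nearest to $\zeta$, with ties broken lexicographically. Divide the segment $[x,y]$ into $n=\lceil|y-x|/\varepsilon\rceil$ equal parts by points $x_0,\dots,x_n$, and count the lattice steps along it:
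$$\Delta^Q(x,y):=\sum_{i=1}^n\big[\varepsilon^{-1}Q(\bar x_i-\bar x_{i-1})\big]\in\mathcal B .$$

**Definition 3.2.** Configurations $X_\varepsilon$ *converge* to $(\mu,u,Q)\in\mathcal M^1_{\mathcal B}(\Omega)\times H^1(\Omega;\mathbb R^3)\times\mathrm{SO}(3)$ if there are rotations $Q_\varepsilon\to Q$ such that, with $\Delta_\varepsilon:=\Delta^{Q_\varepsilon}$,
$$d_H(Y_0(\bar x),Q^TZ_0)\to0, \tag{C1}$$
$$\frac{\varepsilon Q_\varepsilon^T\Delta_\varepsilon(x,y)-(y-x)}{\varepsilon\sqrt L}\to u(y)-u(x), \tag{C2}$$
$$\Delta_\varepsilon(x,y)+\Delta_\varepsilon(y,z)+\Delta_\varepsilon(z,x)\to b_\mu(x,y,z), \tag{C3}$$
in measure on $\Omega$, $\Omega^2$ and $\Omega^3$ respectively.

The left side of (C3) is the closure failure of a Burgers circuit. Both sides lie in $\mathcal B$, so (C3) says that they are equal for most triangles. The limit functional is
$$F[\mu,u,Q]:=\int_\Omega W_Q(\nabla u)\,dx+\Psi_Q^{\rm rel}(\mu,\Omega).$$
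It is unchanged if $(\mu,Q)$ is replaced by $(g\mu,gQ)$ with $g\in G$, or if an infinitesimal rigid motion is added to $u$.

**Theorem 3.3.** *Assume $H^V$. Then $F_\varepsilon$ Γ-converges to $F$, with compactness:*

*(i) If*
$$\sup_\varepsilon F_\varepsilon[X_\varepsilon]<\infty\quad\text{and}\quad\liminf_{\varepsilon\to0}\varepsilon^3\#(X_\varepsilon\cap\Omega)>0, \tag{3.1}$$
*then a subsequence of $X_\varepsilon$ converges.*

*(ii) If $X_\varepsilon\to(\mu,u,Q)$, then $F[\mu,u,Q]\le\liminf F_\varepsilon[X_\varepsilon]$.*

*(iii) For every $(\mu,u,Q)$ there are $X_\varepsilon\to(\mu,u,Q)$ with $\limsup F_\varepsilon[X_\varepsilon]\le F[\mu,u,Q]$.*

The second condition in (3.1) only excludes that $\Omega$ is asymptotically empty.

## 4 From particles to a strain field

### 4.1 Local lattices and interpolation

In this subsection $\varepsilon=1$.

**Lemma 4.1.** *For each $m\ge4r_1$ there are $M\ge m$ and $C_m,\delta>0$ with the following property. Let $y_0\in X$ and $w:=\sum_{y\in X\cap B_M(y_0)}V_y\le\delta$. Then there are $Q\in\mathrm{SO}(3)$ and an injective map $\phi:\mathcal B\cap B_{m+1}\to X$, whose image contains $X\cap B_m(y_0)$, such that*
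$$|\phi(a)-y_0-Q^Ta|\le C_m\sqrt w . \tag{4.1}$$
*Two such labellings, with centres at distance at most $m/2$, differ by a map $a\mapsto ga+a_0$ with $g\in G$ and $a_0\in\mathcal B$.*

*Proof.* Suppose a rotation maps a basis of $\mathcal B$ contained in $Z_0$ to within $\kappa$ of points of $\mathcal B$, with $\kappa$ small. Then it lies within $C\kappa$ of $G$. Indeed, the linear map sending the basis to those points belongs to a finite set. For small $\kappa$ it is therefore a rotation, and it maps $\mathcal B$ into, hence onto, itself.

Call $Q$ a *$\kappa$-frame* at $y$ if $d_H(Y_0(y),Q^TZ_0)\le\kappa$. By (V3), each atom of $B_{M-r_1}(y_0)$ has a $C\sqrt w$-frame. Let $Q$ be a $\kappa$-frame at $y$, and let $y'$ be the atom near $y\pm Q^Ta_i$. The four atoms near $y\pm Q^T\{0,a_1,a_2,a_3\}$ lie in $B_{r_0}(y')$. If $Q'$ is a $C\sqrt w$-frame at $y'$, the first paragraph applies to $Q'Q^T$. Since $G$ preserves $Z_0$, it follows that $Q$ is a $C(\kappa+\sqrt w)$-frame at $y'$.

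Start from a frame $Q$ at $y_0$ and iterate along lattice paths. The number of steps, and hence $M$, depends only on $m$. For each $a\in\mathcal B\cap B_{m+r_0+1}$ we obtain an atom $\phi(a)$ that obeys (4.1) and has $Q$ as a $C_m\sqrt w$-frame. It is unique by the hard core.

Each atom of $B_m(y_0)$ lies in some $B_{r_0}(\phi(a))$. It is thus close to $y_0+Q^T\mathcal B$, and belongs to the image of $\phi$. The last assertion follows from the first paragraph, applied to a tetrahedron labelled by both maps. ∎

We interpolate the labellings by convolution, in the spirit of [23]. Let $\varrho_m$ be a radial mollifier at scale $m\ge10r_1$, and set
$$\zeta_0:=|P|^{-1}1_P*1_P,\qquad\zeta:=\varrho_m*\zeta_0,\qquad I\phi:=\sum_a\zeta_0(\cdot-a)\phi(a),\qquad\tilde\phi:=\varrho_m*I\phi .$$
These kernels are $G$-invariant, and their lattice translates sum to 1. The operator $I$ reproduces affine maps. Indeed, $\sum_a1_P(x-a)a-x$ is periodic with mean zero, so its convolution with $1_P$ vanishes.

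Take $M$ from Lemma 4.1 for the radius $10m$, and a smooth $k_0$ with $1_{B_{2M}}\le k_0\le1_{B_{3M}}$. Set
$$w(x):=\sum_yk_0(x-y)V_y,\qquad w^+(x):=\sum_{y\in B_{3M}(x)}V_y,\qquad U:=\{w<\delta,\ \operatorname{dist}(\cdot,X)<2r_0\}.$$
By Lemma 4.1, $\operatorname{dist}(\cdot,X)$ takes no value in $[r_0,3r_0]$ on $\{w<\delta\}$. Hence $1_U$ is locally constant there.

**Lemma 4.2.** *Let $\tau>0$. Choose $m$ large and then $\delta$ small. Near each $x\in U$, the labelling centred at $\bar x$ defines a smooth chart $\theta:=\tilde\phi^{-1}$, and two charts differ by $\theta\mapsto g\theta+a_0$. Write $\beta:=\nabla\theta=R(\mathrm{Id}+S)$ in polar form. Then on $U$*
$$|S|+|\nabla\beta|\le C\sqrt w,\qquad W_R(S(x))\le\sum_yk(x-y)V_y, \tag{4.2}$$
*where $k\ge0$ is supported in $\overline{B_{3M}}$ and $\int k\le1+\tau$.*

*Proof.* After a rigid motion, $\bar x=0$ and $\phi=\mathrm{id}+v$ with $|v|\le C_m\sqrt w$. Then $\tilde\phi=\mathrm{id}+\tilde v$ with $\|\tilde v\|_{C^2(B_{5m})}\le C_m\sqrt w$. This gives the chart and the first estimate. The transition rule follows from Lemma 4.1 and the invariance of $\zeta$.

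Below, $C$ is independent of $m$, and $o(\cdot)$ refers to $\delta\to0$ at fixed $m$. Let $x^*:=\theta(x)$ and $\mathrm dv(a):=(v(a+z)-v(a))_{z\in Z_1}$. Taylor expansion gives
$$|P|\,W_R(S(x))=q\big((\nabla\tilde v(x^*)z)_z\big)+o(w),\qquad V_{\phi(a)}=q(\mathrm dv(a))+o(w).$$
Since $\mathrm d\tilde v(x^*)=\sum_a\zeta(x^*-a)\,\mathrm dv(a)$, convexity yields
$$q(\mathrm d\tilde v(x^*))\le\sum_a\zeta(x^*-a)V_{\phi(a)}+o(w).$$
The second derivatives of a vector field are linear combinations of the first derivatives of its symmetric gradient. Therefore
$$\big|\mathrm d\tilde v(x^*)-(\nabla\tilde v(x^*)z)_z\big|^2\le C\sup_{B_{r_1}(x^*)}|\nabla^2\tilde v|^2\le Cm^{-5}\int_{B_{2m}}|\operatorname{sym}\nabla Iv|^2 .$$

Apply Lemma 4.1 with the fixed radius $4r_1$ near a point $x'\in B_{2m}$. It shows that $\phi$ is locally within $C(\sum_{y\in B_C(x')}V_y)^{1/2}$ of a rigid motion, whose rotation is within $C_m\sqrt w$ of $\mathrm{Id}$. Hence
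$$|\operatorname{sym}\nabla Iv(x')|^2\le C\sum_{y\in B_C(x')}V_y+o(w).$$
Finally, $|\zeta-|P|\varrho_m|\le Cm^{-4}1_{B_{2m}}$ and $x^*-a=x-\phi(a)+o(1)$. So (4.2) holds with
$$k=(1+\tau/2)\varrho_m+C_\tau m^{-4}1_{B_{4m}}+o(1)1_{B_{3M}},$$
and $\int k\le1+\tau$ for suitable $m$ and $\delta$. ∎

### 4.2 Rigidity

We return to scale $\varepsilon$. Thus $\beta=\varepsilon\nabla\theta$, and all lengths in Section 4.1 are multiplied by $\varepsilon$.

**Proposition 4.3.** *Assume (3.1). Let $\tau>0$, and let $D\Subset\Omega$ be open and convex. For small $\varepsilon$ there are $Q_\varepsilon\in\mathrm{SO}(3)$, a finite union $\omega$ of closed cubes of the grid $\varepsilon\mathbb Z^3$, and a field $\beta$ on $D$ with the following properties, where $S:=\sqrt{\beta^T\beta}-\mathrm{Id}$.*

*(a) $\mathcal H^2(\partial\omega)\le\varepsilon L^4$ and $|\omega|\to0$.*

*(b) $|\beta-Q_\varepsilon|\le C/L$, and $\beta=Q_\varepsilon$ in $\omega$. Outside $\omega$ we have $\beta=\varepsilon\nabla\theta$. The map $\theta$ takes values in $\mathbb R^3/\mathcal B$, and is smooth near each closed grid cube that meets $D$ and is not contained in $\omega$.*

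*(c) $\int_DW_{Q_\varepsilon}(S)\,dx\le(1+2\tau)\,\varepsilon^2L\,F_\varepsilon[X_\varepsilon]$.*

*(d) $d_H(Y_0(\bar x),Q_\varepsilon^TZ_0)\le C/L$ on $D\setminus\omega$. There is a function $\iota$ with $|\iota|\le C$ such that, whenever $|Q'-Q_\varepsilon|\le c$ and $[x,y]\subset D\setminus\omega$,*
$$\Delta^{Q'}(x,y)=\varepsilon^{-1}\int_{[x,y]}\beta+\iota(x)-\iota(y). \tag{4.3}$$

*Proof.* Enlarging $D$, we may assume by the hard core that $\#(X_\varepsilon\cap D)\ge c\varepsilon^{-3}$. Let $\rho_0:=\frac14\operatorname{dist}(D,\partial\Omega)$ and $D^+:=(D)_{2\rho_0}$. The measure $\mathcal E:=\varepsilon^3\sum_{y\in X_\varepsilon\cap\Omega}V_y\delta_y$ has mass at most $C\varepsilon^2L$.

*Step 1: the orientation.* Let $\Phi:\mathrm{SO}(3)\to S^{n-1}$ be a smooth map that induces an embedding of $G\backslash\mathrm{SO}(3)$. Let $\chi:=\chi_0(w/\delta)1_U$, where $\chi_0$ is smooth, equals 1 on $[0,\frac14]$ and vanishes on $[\frac12,\infty)$. The function $f:=\chi\Phi(R)$ is smooth and single-valued on $D^+$.

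Let $K_j:=R^T\partial_jR$. The identity $\operatorname{curl}\beta=0$ gives
$$K_je_k-K_ke_j=\partial_kS\,e_j-\partial_jS\,e_k+O(|\nabla R||S|).$$
The left side is an injective linear function of the three skew matrices $K_j$, because a 3-tensor that is skew in one pair of indices and symmetric in another vanishes. So $K_j$ is a fixed linear function of $\nabla S$, up to $O(|\nabla R||S|)$. It follows that
$$\nabla\Phi(R)=\operatorname{div}(\mathcal A(R)S)+O(|\nabla R||S|),$$
with $\mathcal A$ smooth and $G$-invariant. Using (4.2) and $|\nabla\chi|\le Cw^+/\varepsilon$, we obtain
$$\nabla f=\operatorname{div}f_1+f_2,\qquad|f_1|^2\le Cw^+,\qquad|f_2|\le Cw^+/\varepsilon .$$

Let $B\subset D^+$ be a ball of radius $\rho$, and let $\langle\cdot\rangle_B$ denote the mean over $B$. Every $h$ with $|h|\le1$ and mean zero is the divergence of a field $v\in W_0^{1,4}(B)$ with $\langle|\nabla v|^4\rangle_B\le C$, by Bogovskii's theorem. Then also $|v|\le C\rho$. Testing the equation with $v$ gives
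$$\big\langle|f-\langle f\rangle_B|\big\rangle_B\le C\langle w^+\rangle_B^{1/2}+C\frac\rho\varepsilon\langle w^+\rangle_B . \tag{4.4}$$
The same argument on $D^+$ bounds the mean oscillation of $f$ there by $C\varepsilon L$.

*Step 2: regular points.* Call $x\in(D)_{\rho_0}$ *regular* if
$$\mathcal E(B_\rho(x))\le L^{-2}\varepsilon\rho^2\qquad\text{for all }\rho\ge\varepsilon .$$
By Vitali's lemma, the other points are covered by finitely many balls $B_{5\rho_i}(x_i)$ with $\rho_i\ge\varepsilon$ and $\sum\rho_i^2\le C\varepsilon L^3$. Enclose each ball in a box made of grid cubes, with sides at most $C\rho_i$. The union $\omega$ of these boxes obeys (a).

Let $x$ be regular. For $\varepsilon\le\rho\le\rho_0$, the right side of (4.4) on $B_\rho(x)$ is at most $CL^{-1}(\varepsilon/\rho)^{1/2}+CL^{-2}$. The sum over the $O(L)$ dyadic radii is at most $C/L$. On $B_\varepsilon(x)$ we have $w^+\le CL^{-2}$. There $\chi$ is identically 0 or 1, and $|\nabla f|\le C/(\varepsilon L)$. Consequently
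$$|f(x)-\langle f\rangle_{D^+}|\le C/L\qquad\text{at every regular point.}$$
Since $|f|=\chi$, either $\chi=0$ at all regular points or $\chi=1$ at all of them. In the first case all atoms of $D$ lie in $\omega$, and their number is $o(\varepsilon^{-3})$. This is excluded.

*Step 3: conclusion.* Let $Q_\varepsilon$ be a value of $R$ at one regular point. At every regular point, exactly one branch of $\beta$ is within $C/L$ of $Q_\varepsilon$. Charts with this branch differ by translations in $\mathcal B$. This defines $\theta$ and $\beta$ as in (b). Integrating (4.2) gives (c).

The first part of (d) follows from (4.1). The same estimate shows that each term of $\Delta^{Q'}$ is the difference of the labels of two atoms. Thus (4.3) holds with $\iota(x):=\theta(x)-\phi^{-1}(\bar x)$, which does not depend on the chart. ∎

By (a) and (b),
$$|\operatorname{curl}\beta|(D)\le C\varepsilon L^4. \tag{4.5}$$

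## 5 Straight dislocations in a cylinder

### 5.1 Linearization outside small balls

We use two results on a bounded connected Lipschitz set $U\subset\mathbb R^3$. The first is the rigidity estimate of Conti and Garroni [5]: for every $\beta\in L^{3/2}(U)$ there is $R\in\mathrm{SO}(3)$ with
$$\|\beta-R\|_{L^{3/2}}\le C\|\operatorname{dist}(\beta,\mathrm{SO}(3))\|_{L^{3/2}}+C|\operatorname{curl}\beta|(U). \tag{5.1}$$
The second is due to Cagnetti, Chambolle and Scardia [4]. Let $1<p<\infty$, and let $v\in SBV(U;\mathbb R^3)$ have jump set $J_v$ and approximate symmetric gradient $e(v)$. Then there is $v'\in W^{1,p}(U;\mathbb R^3)$ with
$$|\{v'\ne v\}|\le C\,\mathcal H^2(J_v)^{3/2},\qquad\|e(v')\|_{L^p}\le C\|e(v)\|_{L^p}, \tag{5.2}$$
provided the right sides are finite.

**Lemma 5.1.** *Let $N_j$ be covers with $\|N_j\|\to0$. Let $\beta_j$ be bounded in $L^\infty(U)$, and set $S_j:=\sqrt{\beta_j^T\beta_j}-\mathrm{Id}$. Let $R_j\in\mathrm{SO}(3)$, $\delta_j>0$, $v_j\in BV(U)$, and $A_j\to A$ in $L^{5/4}(U)$. Assume that*
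$$R_j^T\beta_j-\mathrm{Id}=\delta_j(\nabla v_j+A_j)\quad\text{as measures in }U\setminus N_j,$$
$$\|\beta_j-R_j\|_{L^{3/2}(U)}^{6/5}=o(\delta_j),\qquad\|S_j\|_{L^2(U\setminus N_j)}\le C\delta_j .$$
*Along a subsequence there are skew matrices $K_j$, vectors $c_j$ and $u\in W^{1,5/4}(U)$ such that $v_j-K_jx-c_j\to u$ in measure and*
$$\delta_j^{-1}S_j1_{U\setminus N_j}\rightharpoonup\operatorname{sym}(\nabla u+A)\quad\text{in }L^2(U).$$
*Moreover $|K_j|\le C+C\delta_j^{-1}\|\beta_j-R_j\|_{L^{3/2}}$.*

*Proof.* We have $|S_j-\operatorname{sym}(R_j^T\beta_j-\mathrm{Id})|\le C|\beta_j-R_j|^2$. Since $\beta_j$ is bounded, the right side has $L^{5/4}$ norm at most $C\|\beta_j-R_j\|_{L^{3/2}}^{6/5}=o(\delta_j)$.

The function $v_j1_{U\setminus N_j}$ is in $SBV(U)$, and its jump set has area at most $4\pi\|N_j\|$. Its symmetric gradient is $(\delta_j^{-1}S_j-\operatorname{sym}A_j)1_{U\setminus N_j}+o(1)$ in $L^{5/4}$. Let $v_j'$ be given by (5.2) with $p=5/4$. By Korn's inequality, a subsequence of $v_j'-K_jx-c_j$ converges weakly in $W^{1,5/4}$ to some $u$.

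Outside sets of vanishing measure, $v_j$ and $v_j'$ coincide, and so do their approximate gradients. This identifies both limits and gives the bound on $K_j$. ∎

### 5.2 Lower bound for a cylinder

**Lemma 5.2.** *For each $\tau\in(0,\frac1{20})$ there are $\Lambda>100$ and $\eta,\varepsilon_0>0$ such that the following holds for $\varepsilon<\varepsilon_0$ and $h\ge\varepsilon^{1-\tau}$.*

*Let $T$ be a solid cylinder with radius $h/20$, height $(1-\tau)h$, and axis $\Sigma$ of direction $t$. Let $T'$ be the closed coaxial cylinder of radius $5h/\Lambda$. Suppose that $|\beta-Q|\le\eta$ for some $Q\in\mathrm{SO}(3)$, that*
$$\int_T|S|^2\le L^6\varepsilon^2h,\qquad|\operatorname{curl}\beta|(T)\le L^6\varepsilon h,$$
*and that*
$$\operatorname{curl}(\beta/\varepsilon+\sigma)=b\otimes t\,\mathcal H^1\llcorner\Sigma\quad\text{in }T.$$
*Here $b\in\mathcal B$, and $\sigma$ is a finite measure concentrated on $T'\cup N$ for a cover with $\|N\|\le\eta h^2$. Then*
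$$\int_{T\setminus(T'\cup N)}W_Q(S)\,dx\ge(1-\tau)^4\,\varepsilon^2h\,\psi(b,Qt)\log\Lambda .$$

*Proof.* Choose $\Lambda$ so that $\log(\Lambda/100)\ge(1-\tau)\log\Lambda$. Require also that the quotient in (2.1), for height $1-\tau$ and radii $1/20$ and $5/\Lambda$, be at least $(1-\tau)\psi$ for all $b$ and $Q$.

Suppose the conclusion fails along sequences with $\eta_j,\varepsilon_j\to0$. Then $b_j\ne0$. Rotate and rescale space so that the axis is vertical and the cylinder has height $1-\tau$. A rotation $O$ replaces $\beta$ by $\beta(O\,\cdot)O$ and $Q$ by $QO$, which leaves the statement unchanged. We may assume that $Q_j\to Q_*$ and $\hat b_j:=b_j/|b_j|\to b_*$. Set $\delta_j:=\varepsilon_j|b_j|/h_j\ge c\,\varepsilon_j/h_j$.

By (5.1) there are rotations $R_j\to Q_*$ with $\|\beta_j-R_j\|_{L^{3/2}}\le CL_j^6\varepsilon_j/h_j$. Since $\varepsilon_j/h_j\le\varepsilon_j^\tau$, the power $6/5$ of this norm is $o(\delta_j)$.

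The solid cylinder is convex. The curl condition therefore gives $v_j\in BV(T)$ with
$$R_j^T\beta_j-\mathrm{Id}=\delta_j(\nabla v_j+R_j^TA_{\hat b_j})\quad\text{outside }T'\cup N_j .$$
The failure of the conclusion gives $\|S_j\|_{L^2(T\setminus(T'\cup N_j))}\le C\delta_j$. Lemma 5.1 applies on $T\setminus T'$. By lower semicontinuity,
$$(1-\tau)^4\psi(b_*,Q_*e_3)\log\Lambda\ge\int_{T\setminus T'}W_{Q_*}(\nabla u+Q_*^TA_{b_*})\ge(1-\tau)^3\psi(b_*,Q_*e_3)\log\Lambda ,$$
a contradiction. ∎

## 6 Compactness and lower bound

Assume (3.1) and fix $\tau\in(0,\frac1{20})$. Take $D$, $\omega$ and $\beta$ from Proposition 4.3, and pass to a subsequence with $Q_\varepsilon\to Q$. Take $\Lambda$ and $\eta$ from Lemma 5.2, and reduce $\eta$ so that it is much smaller than $\tau$ and $1/\Lambda$. Constants may depend on these choices.

### 6.1 Coarsening the defect set

**Definition 6.1.** A *skeleton at scale $r$* in a convex open set $D'\subset D$ is a pair $(\nu,N)$ with the following properties. The cover $N$ contains $\partial\omega\cap D'$, its radii are at most $r$, and $\|N\|\le r$. The network $\nu$ satisfies
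$$\operatorname{curl}(\beta/\varepsilon+\sigma)=\nu\quad\text{in }D'$$
for some finite measure $\sigma$ concentrated on $N$. The *length* of the skeleton is $\mathcal H^1(\operatorname{supp}\nu)$.

No bound is imposed on the multiplicities of $\nu$ or on the mass of $\sigma$.

**Lemma 6.2.** *For small $\varepsilon$ there is a skeleton in $D$ at scale $\varepsilon^{1-\tau}$ of length at most $4L^4$.*

*Proof.* Let $v$ be a branch of $\theta$ on each grid cube not contained in $\omega$, and let $v(x)=Q_\varepsilon x/\varepsilon$ in $\omega$. Then $\nabla v=\beta/\varepsilon+\sigma+\sigma_1$. Here $\sigma$ is the jump part on $\partial\omega$, and $\sigma_1$ consists of constant jumps in $\mathcal B$ across the other faces.

Thus $\operatorname{curl}(\beta/\varepsilon+\sigma)=-\operatorname{curl}\sigma_1$ is a network on the grid edges, and in $D$ it vanishes outside $\partial\omega$. Let $\nu$ consist of its edges that meet $D$. Let $N$ consist of the balls of radius $\varepsilon$ centred on the faces of $\partial\omega$. The bounds follow from Proposition 4.3(a). ∎

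We recall the theorem of Jones and Okikiolu [18, 22]. For a compact connected set $E\subset\mathbb R^3$ and a dyadic cube $I$, let $t_E(I)$ be the smallest radius of a tube about a straight line that contains $E\cap3I$. Then
$$\sum_I\frac{t_E(I)^2}{\operatorname{side}(I)}\le C\,\mathcal H^1(E). \tag{6.1}$$

**Proposition 6.3.** *Let $0<a'<a\le1-\tau$, and let $D''\Subset D'\subset D$ be convex and open. Let $(\nu,N)$ be a skeleton in $D'$ at scale $r=\varepsilon^a$, of length at most $\ell\in[1,L^5]$. For small $\varepsilon$ there is a skeleton $(\nu^g+\nu^b,N')$ in $D''$ at scale $r'=\varepsilon^{a'}$ such that*
$$\Psi_Q(\nu^g)\le\frac1{(1-\tau)^5(a-a')\,\varepsilon^2L}\int_{D\cap N'}W_Q(S)\,dx,\qquad\mathcal H^1(\operatorname{supp}\nu^b)\le\frac{C\ell}{\sqrt L}. \tag{6.2}$$

*Proof.* Let $\rho_j:=\Lambda^jr$, and let $J$ be the largest index with $\rho_J\le r'/(200\ell)$. Then $J\log\Lambda=(a-a')L-O(\log L)$.

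Denote by $\gamma$ the connected components of $\operatorname{supp}\nu$, and by $d_\gamma$ their diameters, so that $\sum d_\gamma\le\ell$. Let $B_\gamma$ be a closed ball of radius $5d_\gamma$ centred on $\gamma$. For $\rho\ge r$ set
$$\Gamma_\rho:=\bigcup_{d_\gamma>\rho}\gamma,\qquad N_\rho:=N\cup\bigcup_{d_\gamma\le\rho}B_\gamma,\qquad O_\rho:=\bigcup_\gamma(\gamma)_{4\min\{\rho,d_\gamma\}} .$$
The sets $O_\rho$ increase with $\rho$. Let $\mathcal P_\rho$ be a maximal $\rho$-separated subset of $\Gamma_\rho$. The balls $B_{\rho/2}(p)$, $p\in\mathcal P_\rho$, are disjoint, and each contains length at least $\rho/2$ of $\Gamma_\rho$. Hence $\#\mathcal P_\rho\le2\ell/\rho$.

*Step 1: few points are bad.* Call $p\in\mathcal P_\rho$ *good* if the following hold for $B=B_{20\rho}(p)$, and *bad* otherwise:

1. $\Gamma_\rho\cap B$ lies within $\eta\rho$ of a straight line.
2. The squared radii of the balls of $N_\rho$ that meet $B$ sum to at most $\eta\rho^2$.
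3. $\int_{B\cap D}|S|^2\le L^6\varepsilon^2\rho$ and $|\operatorname{curl}\beta|(B\cap D)\le L^6\varepsilon\rho$.

Let $n_j$ be the number of bad points of $\mathcal P_{\rho_j}$. We claim that
$$\sum_{j=1}^J\rho_jn_j\le C\ell . \tag{6.3}$$

For condition 1, call two components adjacent if their distance is at most $40\min\{d_\gamma,d_{\gamma'}\}$. Choose a rooted spanning tree in each connected class of this graph. Join each component other than the root to its parent by a shortest segment, which has length at most $40d_\gamma$. We obtain compact connected sets $E$ of total length at most $41\ell$.

Any two components of $\Gamma_\rho$ that meet $B$ are adjacent, so $\Gamma_\rho\cap B$ lies in a single $E$. If condition 1 fails at $p$, then $t_E(I)\ge\eta\rho$ for the dyadic cube $I\ni p$ with side in $[20\rho,40\rho)$. Each pair $(E,I)$ arises in this way a bounded number of times. By (6.1), these points contribute at most $C\ell$ to (6.3).

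For condition 2, the balls of $N_\rho$ have radius at most $5\rho$, so each meets a bounded number of the balls $B$. The contribution is at most
$$C\sum_j\frac1{\rho_j}\Big(\|N\|+\sum_{d_\gamma\le\rho_j}d_\gamma^2\Big)\le C\Big(1+\sum_\gamma d_\gamma\Big)\le C\ell .$$

For condition 3, the balls $B$ have bounded overlap. By Proposition 4.3(c) and (4.5), the contribution is at most $CL^{-2}$ for each $j$. This proves (6.3).

*Step 2: choice of the scale.* Define
$$N':=N_{\rho_J}\cup\bigcup_{p\in\mathcal P_{\rho_J}}\overline{B_{5\rho_J}(p)} .$$
This cover contains $O_{\rho_J}$, its radii are at most $r'$, and $\|N'\|\le r+75\rho_J\ell\le r'$.

By (6.3), all but $C\sqrt L$ indices satisfy $\rho_jn_j\le\ell/\sqrt L$. The shells $O_{\rho_j}\setminus O_{\rho_{j-1}}$ are disjoint. So one of these indices, with $\rho:=\rho_j$, also satisfies
$$\int_{D\cap O_\rho\setminus O_{\rho/\Lambda}}W_Q(S)\le\frac1{J-C\sqrt L}\int_{D\cap N'}W_Q(S). \tag{6.4}$$

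*Step 3: the new network.* Subdivide $\nu$ into edges of length at most $\rho/100$. Let $\Pi$ map each vertex in $\Gamma_\rho$ to a nearest point of $\mathcal P_\rho$, and all vertices of any other component to one point of that component. Let $\Pi\nu$ be obtained by replacing each edge $[x,y]$ with $[\Pi x,\Pi y]$ and adding multiplicities.

The quadrilateral $x,y,\Pi y,\Pi x$ bounds two triangles. When we sum over the edges, the sides $[x,\Pi x]$ cancel at all vertices in $D'$, because $\nu$ is closed there. Hence
$$\operatorname{curl}(\beta/\varepsilon+\sigma')=\Pi\nu\quad\text{at distance greater than }\rho\text{ from }\mathbb R^3\setminus D' . \tag{6.5}$$
The measure $\sigma'$ is concentrated on $N_\rho$ and on triangles of diameter at most $3\rho$ with vertices in $\Gamma_\rho$. All these sets lie in $N'$.

The edges of $\Pi\nu$ join points of $\mathcal P_\rho$ at distance between $\rho$ and $3\rho$, and each point lies on a bounded number of them. Keep the edges that meet $D''$. Let $\nu^b$ consist of those with a bad endpoint, and $\nu^g$ of the others. Then $(\nu^g+\nu^b,N')$ is a skeleton in $D''$, and the second bound in (6.2) holds.

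*Step 4: the good edges.* Let $[p,p']$ be an edge of $\nu^g$, with length $h$, direction $t$ and multiplicity $b$. Let $\lambda$ be the line in condition 1 at $p$. Order the points of $\mathcal P_\rho\cap B_{20\rho}(p)$ by their projections on $\lambda$.

Every edge $[p_1,p_2]=[\Pi x,\Pi y]$ that meets $B_{10\rho}(p)$ joins consecutive points. Indeed, suppose a point $p_3$ lay between them. Then $|x-p_1|\le|x-p_3|$ and $|y-p_2|\le|y-p_3|$ would give $|x-y|\ge\frac12|p_1-p_2|-C\eta\rho>\rho/100$.

Let $T\supset T'$ be the cylinders of Lemma 5.2, centred at the midpoint of $[p,p']$ and with axis along it. The edges near $p$ make angles at most $C\eta$ with $\lambda$, and $\eta\ll\tau$. So each such cylinder projects on $\lambda$ into the interior of the projection of its own edge. It follows that $T$ meets no other edge of $\Pi\nu$, and that the cylinders of distinct edges of $\nu^g$ are disjoint.

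The triangles of Step 3 with vertices in $\Gamma_\rho$ that meet $T$ lie within $\eta\rho$ of $\lambda$. The set $T\cap(\Gamma_\rho)_{4\rho/\Lambda}$ lies within $(4/\Lambda+\eta)\rho$ of $\lambda$. Inside $T$, the line $\lambda$ is within $C\eta\rho$ of the axis. Since $\eta\ll1/\Lambda$, both sets meet $T$ only in $T'$.

By (6.5) and conditions 2 and 3, Lemma 5.2 applies, with the balls of $N_\rho$ that meet $T$. Moreover
$$T\setminus(T'\cup N_\rho)\subset O_\rho\setminus O_{\rho/\Lambda}.$$
Summing over the edges of $\nu^g$ gives
$$(1-\tau)^4\varepsilon^2\,\Psi_Q(\nu^g)\log\Lambda\le\int_{D\cap O_\rho\setminus O_{\rho/\Lambda}}W_Q(S).$$
With (6.4), this proves the first bound in (6.2). ∎

### 6.2 Removing the remainder

The network $\nu^b$ is short, but its multiplicities may be large. We remove it using the ball construction of Jerrard and Sandier [17, 25].

**Lemma 6.4.** *Let $\nu=\nu^g+\nu^b$ be closed in $D'$, with $|\nu^g|(\mathbb R^3)\le C$ and $\mathcal H^1(\operatorname{supp}\nu^b)<\kappa\to0$. Let $D''\Subset D'$. Then there are a cover $N^*$ with $\|N^*\|\to0$ and a network $\nu^*$ such that*
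$$\Psi_Q^{\rm rel}(\nu^*,D'')\le\Psi_Q(\nu^g)+o(1),$$
*and $\nu^*-\nu$ is the curl of a finite measure concentrated on $N^*$.*

*Proof.* By merging balls, cover $\operatorname{supp}\nu^b$ with the interiors of finitely many disjoint closed balls whose radii sum to at most $\kappa$. The ball construction gives families $\mathcal N_s$, $s\ge0$, of disjoint balls with increasing union and total radius at most $\kappa\exp s$. Between finitely many merging times, each ball grows concentrically with $\frac d{ds}\operatorname{rad}B=\operatorname{rad}B$. By the coarea formula,
$$\int_0^{\frac12\log\frac1\kappa}\sum_{B\in\mathcal N_s}\operatorname{rad}(B)\sum_{x\in\partial B\cap\operatorname{supp}\nu}|b(x)|\,ds\le|\nu^g|(\mathbb R^3).$$
Choose $s$ such that the spheres are transversal to $\nu$ and the integrand is at most $C/\log\frac1\kappa$. Let $N^*$ consist of the balls of $\mathcal N_s$ that meet $D''$. They are contained in $D'$, and their total radius is at most $\sqrt\kappa$.

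In each of them, replace $\nu$ by the segments joining the centre to the points of $\partial B\cap\operatorname{supp}\nu$, with the corresponding multiplicities. The change is a closed network in the ball, so it bounds a cone there. The new segments have total mass $o(1)$. We conclude by $\psi^{\rm rel}\le\min\{\psi,C|b|\}$. ∎

### 6.3 Lower bound

**Proposition 6.5.** *Let $D_*\Subset D$ be open and convex. Along a subsequence there are $\hat Q_\varepsilon\to Q$, $\mu\in\mathcal M^1_{\mathcal B}(D_*)$ and $u\in H^1(D_*)$ such that (C1)–(C3) hold on $D_*$ with the rotations $\hat Q_\varepsilon$, and*
$$\int_{D_*}W_Q(\nabla u)\,dx+\Psi_Q^{\rm rel}(\mu,D_*)\le(1+C_0\tau)\liminf_{\varepsilon\to0}F_\varepsilon[X_\varepsilon].$$
*The constant $C_0$ is absolute.*

*Proof. Step 1: the dislocations.* Choose nested convex sets between $D_*$ and $D$. Starting from Lemma 6.2, apply Proposition 6.3 eight times, lowering the exponent by $\tau$ each time. Since $\psi\ge c$ on nonzero lattice vectors, the lengths obey
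$$\ell_{k+1}\le C+C\ell_k/\sqrt L,\qquad\ell_0=4L^4 .$$
Thus $\ell_8\le C$, at scale $\varepsilon^{1-9\tau}$. Apply Proposition 6.3 once more, with $a=1-9\tau$ and $a'=\tau$. Now $\nu^g$ has bounded mass, and $\nu^b$ has length at most $C/\sqrt L$.

Lemma 6.4 gives a network $\nu_\varepsilon$ and a cover $N:=N'\cup N^*$ with $\|N\|\to0$. They satisfy
$$\operatorname{curl}(\beta/\varepsilon+\sigma)=\nu_\varepsilon\quad\text{in }D_*, \tag{6.6}$$
with $\sigma$ concentrated on $N$, and
$$\Psi_Q^{\rm rel}(\nu_\varepsilon,D_*)\le\frac1{(1-\tau)^5(1-10\tau)\,\varepsilon^2L}\int_{D\cap N}W_Q(S)+o(1). \tag{6.7}$$
By Theorem 2.1(i), a subsequence of $\nu_\varepsilon$ converges to some $\mu\in\mathcal M^1_{\mathcal B}(D_*)$.

*Step 2: the displacement.* Let $\delta:=\varepsilon\sqrt L$. By (4.5) and (5.1), there are rotations $R_\varepsilon\to Q$ with $\|\beta-R_\varepsilon\|_{L^{3/2}(D_*)}\le C\varepsilon L^4$. By Theorem 2.1(ii), $\nu_\varepsilon=\operatorname{curl}A_\varepsilon$ with $A_\varepsilon$ bounded in $L^{3/2}$. So (6.6) gives $v_\varepsilon\in BV(D_*)$ with
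$$R_\varepsilon^T\beta-\mathrm{Id}=\delta\big(\nabla v_\varepsilon+L^{-1/2}R_\varepsilon^TA_\varepsilon\big)\quad\text{in }D_*\setminus N. \tag{6.8}$$
Lemma 5.1 yields $u$ and skew matrices with $|K_\varepsilon|\le CL^4$, and
$$\int_{D_*}W_Q(\nabla u)\le\liminf\frac1{\varepsilon^2L}\int_{D_*\setminus N}W_Q(S).$$
In particular $u\in H^1(D_*)$, by Korn's inequality. Add this bound to (6.7). The two integrals are over disjoint sets, so Proposition 4.3(c) and lower semicontinuity give the asserted inequality.

*Step 3: convergence.* Set $\hat Q_\varepsilon:=R_\varepsilon\exp(\delta K_\varepsilon)$. Condition (C1) follows from Proposition 4.3(d).

The pairs $(x,y)\in D_*^2$ whose segment meets $N$ have measure at most $C\|N\|$. Any other segment avoids $\partial\omega$, and so avoids $\omega$ unless $x\in\omega$. Hence, outside a set of pairs of vanishing measure, the segment avoids $N\cup\omega$ and (4.3) holds.

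Integrate (6.8) along such segments. The function $\int_{[x,y]}A_\varepsilon$ is bounded in $L^1(D_*^2)$, and $\delta^2L^8=o(\delta)$. Therefore, in measure,
$$\hat Q_\varepsilon^T\int_{[x,y]}\beta=(y-x)+\delta\big(v_\varepsilon(y)-v_\varepsilon(x)-K_\varepsilon(y-x)\big)+o(\delta).$$
Together with (4.3), this gives (C2).

If the three sides of a triangle avoid $N\cup\omega$, then (4.3) shows that the left side of (C3) equals $\varepsilon^{-1}\oint\beta$. Mollifying (6.6) and using Stokes' theorem, we see that this equals $b_{\nu_\varepsilon}(x,y,z)$ for almost every such triangle. Lemma 2.2 gives (C3). ∎

## 7 Upper bound

**Proposition 7.1.** *Let $\mu$ be a network closed in $\mathbb R^3$ with $|\mu|(\partial\Omega)=0$. Let $u\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $Q\in\mathrm{SO}(3)$. There are configurations $X_\varepsilon\to(\mu,u,Q)$, with $Q_\varepsilon=Q$, such that*
$$\limsup_{\varepsilon\to0}F_\varepsilon[X_\varepsilon]\le\int_\Omega W_Q(\nabla u)\,dx+\Psi_Q(\mu,\Omega).$$

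*Proof.* Take $\gamma$, $d$ and $\xi$ from Theorem 2.1(iv). As in [6], set
$$H:=\varepsilon\sqrt L\,\nabla u+\varepsilon\xi,\qquad\beta:=Q(\mathrm{Id}+H).$$
With $\kappa:=\varepsilon\sqrt L+\varepsilon/d$, we have $|H|\le C\kappa$ and $\varepsilon|\nabla H|\le C\kappa^2$. The circulations of $\beta/\varepsilon$ lie in $\mathcal B$. So $\beta=\varepsilon\nabla\theta$ for a smooth map $\theta:\mathbb R^3\setminus\gamma\to\mathbb R^3/\mathcal B$. For a large constant $M$, define
$$X_\varepsilon:=\{y:\theta(y)=0,\ d(y)>M\varepsilon\}.$$
On $\{d>M\varepsilon/2\}$ we have $|\beta-Q|\le C/M$. Thus $X_\varepsilon$ is locally a subset of a slightly deformed lattice, and satisfies the hard-core constraint.

At most $C/\varepsilon$ atoms have $d\le2M\varepsilon$, and they contribute $O(1/L)$ to $F_\varepsilon$. For any other atom $y$, let $P_y$ be the preimage of $P$ under the local branch of $\theta$ that vanishes at $y$. These cells are essentially disjoint, and $|P_y|=\varepsilon^3|P|(1+O(\kappa))$. For every $x\in P_y$,
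$$Y_1(y)=\big\{(\mathrm{Id}-H(x))Q^Tz+O(\kappa(x)^2):z\in Z_1\big\}.$$
By (V1) and (V2), there is a bounded function $\varpi$ with $\varpi(0+)=0$ such that
$$\varepsilon^3V_y\le\int_{P_y}\big(W_Q(H)+\varpi(\kappa)\kappa^2\big)\,dx .$$

Sum over $y\in\Omega$. The cells lie in $(\Omega)_{C\varepsilon}\cap\{d>\varepsilon\}$, where $\int\kappa^2\le C\varepsilon^2L$. The region $\{d<\varepsilon L\}$ contributes $O(\varepsilon^2\log L)$ to this integral, and $\kappa\to0$ uniformly elsewhere. So the error term is $o(\varepsilon^2L)$. The mixed term in $W_Q(H)$ is $O(\varepsilon^2\sqrt L)$, because $\xi\in L^1_{\rm loc}$. Theorem 2.1(iv) and $|\mu|(\partial\Omega)=0$ now give the energy bound.

Condition (C1) holds at every point outside $\gamma$. For a fixed segment disjoint from $\gamma$, formula (4.3) holds for small $\varepsilon$, by the same argument as before. This gives (C2) and (C3) almost everywhere. ∎

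## 8 Proofs of the main results

*Proof of Theorem 3.3.* We first compare limits. Suppose that (C1)–(C3) hold on an open convex set for the data $(\hat Q_\varepsilon,\mu,u,Q)$ of Proposition 6.5, and also for other data $(Q'_\varepsilon,\mu',u',Q')$.

By (C1), $Q'=gQ$ with $g\in G$. Replacing $(\beta,\hat Q_\varepsilon,\mu)$ by $(g\beta,g\hat Q_\varepsilon,g\mu)$, we may assume $Q'=Q$. By (4.3), the two functions $\Delta_\varepsilon$ then agree outside a set of vanishing measure. Lemma 2.2 gives $\mu'=\mu$. Subtracting the two relations (C2) shows that
$$\frac{Q_\varepsilon'^T\hat Q_\varepsilon-\mathrm{Id}}{\varepsilon\sqrt L}$$
converges to a matrix $K$, necessarily skew, and that $u'-u-Kx$ is constant.

(i) Apply Proposition 6.5 on an increasing sequence of convex sets $D_k$ exhausting $\Omega$, with $\tau=1/30$, and take a diagonal subsequence. By the comparison, the rotations obtained for $D_1$ can be used on every $D_k$. This changes the limit on $D_k$ only by an element of $G$ and an infinitesimal rigid motion.

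The limits therefore combine to a triple $(\mu,u,Q)$ on $\Omega$. The energy bound is uniform in $k$. Hence $\mu$ has finite mass and $\operatorname{sym}\nabla u\in L^2(\Omega)$, so that $u\in H^1(\Omega)$.

(ii) Pass to a subsequence along which $F_\varepsilon[X_\varepsilon]$ tends to its lower limit, which we may assume finite. If $Y_0(\bar x)$ is close to $Q^TZ_0$, the Voronoi cell of $\bar x$ has diameter at most $C\varepsilon$. So (C1) implies the second condition in (3.1). By the comparison, Proposition 6.5 holds for the given limit. Let $\tau\to0$ and $D_*\uparrow\Omega$.

(iii) Approximate $u$ in $H^1(\Omega)$ by smooth maps, and $\mu$ by the networks of Theorem 2.1(iii). These have bounded mass in $\Omega$, so their fluxes converge in measure by Lemma 2.2. Convergence in measure is metrizable. Proposition 7.1 and a diagonal argument conclude the proof. ∎

*Proof of Proposition 3.1.* Take $\varepsilon=1$ and $r_0=1.2$, and choose a basis spanning a regular tetrahedron. Call two atoms *neighbours* if their distance is at most $1+\alpha$. The kissing number in three dimensions is 12. By compactness, for small $\alpha$ every atom has at most twelve neighbours, so $V\ge0$. The rest of (V1), condition (V2) and the formula for $\mathbb C$ follow directly, using $|P|=1/\sqrt2$.

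It remains to prove (V3). Suppose some atom of $B_{r_1}(x)$ has fewer than twelve neighbours, or has another atom at a distance in $[1.6,1.65]$. Then the sum in (V3) is at least $\frac12\min\{1,c\}$, which suffices because $d_x$ is bounded.

Assume that neither happens. We claim that, for $\alpha$ small and $r_1$ large, $X$ is as close as we wish to a rigid copy of $\mathcal B$ in $B_{2.9}(x)$. Otherwise, letting $\alpha\to0$ and $r_1\to\infty$, we obtain a packing of balls of diameter 1 which is not face-centered cubic, in which each ball touches twelve others, and in which no two centres have distance in $(1.6,1.65)$.

By Hales's theorem [16], every packing in which each ball touches twelve others is a stacking of hexagonal layers. Every such stacking other than the face-centered cubic one has two centres at distance $\sqrt{8/3}\in(1.6,1.65)$. This proves the claim.

The nineteen points of $\mathcal B\cap B_{3/2}$ are the vertices of the eight tetrahedra and six octahedra around the origin. The edge framework of each cell is infinitesimally rigid, and the cells are connected through triangular faces. The whole framework is therefore infinitesimally rigid. For sufficiently close configurations this gives
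$$\sum_{\text{edges}}(|y-y'|-1)^2\ge c\,d_x^2 .$$
Each of the nineteen atoms has twelve neighbours, and only twelve other atoms within distance 1.2. So all these edges join neighbours. The quadratic lower bound on $\varphi$ now gives (V3). ∎
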